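\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[margin=1.15in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{quest}[thm]{Question}
\makeatletter\let\c@equation\c@thm\makeatother
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\ev}{\mathrm{ev}}

\title{Slice surfaces that need local maxima}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A surface in the four-ball is ribbon if it has no local maxima. For every compact connected surface $S$ with boundary and first Betti number at least three, we construct a link that bounds a smooth copy of $S$ but no ribbon surface of Euler characteristic $\chi(S)$ or more. This disproves the conjecture of Gilmer and Livingston that the nonorientable ribbon genus of a knot equals its nonorientable four-ball genus. The conjecture fails already for three crosscaps, and the gap can grow linearly. The slice--ribbon problem for connected surfaces is left undecided in only seven topological types, one of which is the disk.
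\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The nonorientable four-ball genus $\gamma_4(K)$ of a knot is the least first Betti number of a smooth nonorientable surface in $B^4$ with boundary $K$. Batson \cite{Ba} proved that it is unbounded, and Ozsv\'ath, Stipsicz and Szab\'o \cite{OSS} bounded it below using unoriented knot Floer homology. Fan \cite{Fan} constructed the maps on this homology induced by unoriented link cobordisms. He does so by cutting a cobordism into elementary pieces, among them band moves and the disk-stabilizations and destabilizations that come from local minima and maxima. With these maps, Gong and Marengon \cite{GM} showed that a surface of least genus may need arbitrarily many local minima.

Does a surface of least genus ever need a local maximum? A smooth surface in $B^4$ is \textbf{\textit{ribbon}} if the radial function has no local maxima in its interior. For disks the question is the slice--ribbon problem of Fox \cite{Fox}. Gilmer and Livingston \cite{GL} defined the nonorientable ribbon genus $\gamma_r(K)$ by minimizing over nonorientable ribbon surfaces. They bounded it below by Casson--Gordon invariants and conjectured that $\gamma_r=\gamma_4$. The orientable version in higher genus and the weak version for links are listed as open in \cite[Section 2.2.2]{DHJM}.

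We answer the question for all but finitely many connected surfaces. By a \textbf{\textit{surface for}} a link $L$ we mean a compact, locally flat, properly embedded surface $F\subset B^4$ with boundary $L$ and no closed components. It need not be connected or orientable. We put $h(F)=1-\chi(F)$, which is $b_1(F)$ when $F$ is connected. We call $F$ \textbf{\textit{homotopy-ribbon}} if $\pi_1(S^3\setminus L)\to\pi_1(B^4\setminus F)$ is onto. Ribbon surfaces are homotopy-ribbon.

\begin{thm}\label{main}
Let $S$ be a compact connected surface with nonempty boundary and $b_1(S)\ge3$. There is a link $L\subset S^3$ that bounds a smoothly and properly embedded copy of $S$ in $B^4$, such that every homotopy-ribbon surface $F$ for $L$ satisfies
\[h(F)>(1+10^{-6})\,b_1(S).\]
\end{thm}

\begin{cor}\label{cor}
Put $\varepsilon=10^{-6}$.
\begin{enumerate}[\rm(1)]
\item For every $h\ge3$ there is a knot with $\gamma_4\le h$ and $\gamma_r>(1+\varepsilon)h$. In particular the conjecture of Gilmer and Livingston is false.
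\item For every $g\ge2$ there is a knot of smooth slice genus at most $g$ whose ribbon genus exceeds $(1+\varepsilon)g$.
\item For every $k\ge4$ there is a $k$-component link that bounds a smooth connected planar surface, while each of its connected orientable ribbon surfaces has genus greater than $\varepsilon(k-1)/2$.
\item Let $S$ and $L$ be as in Theorem \ref{main}. Every smooth surface $F$ for $L$ with $h(F)\le b_1(S)$ has more than $\varepsilon b_1(S)/2$ local maxima. On the other hand, $L$ is concordant to a link that bounds a ribbon copy of $S$. So $\gamma_r$ is not a concordance invariant.
\end{enumerate}
\end{cor}

The proof has three steps.
\begin{enumerate}[\textbf{Step} 1:]
\item We build a smooth surface whose group has an extra generator $x$, which satisfies an equation with coefficients in the link group. Several strips of the surface run parallel to $x$.
\item We tie complicated tangles into the two ends of these strips. Twisted signatures then force every homotopy-ribbon surface of comparable complexity to imitate the strips in its finite quotients.
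\item We count Betti numbers of finite covers. If such a surface were as simple as $S$, its group would have a finite quotient in which the equation both has a solution and has none.
\end{enumerate}

\subsection{The difference between slice and ribbon surfaces}
The equation is $z^{-1}gz^2v=1$. Its exponent sum in $z$ is one, so a solution can be adjoined to the group of a surface without changing the surface or the four-ball abstractly. Its derivative is, up to a unit, $2g-1$, which vanishes modulo $7$ when $g$ acts as $4$. For this reason the equation can have no solution in a finite quotient of the link group. A homotopy-ribbon surface has no other place to find one.

Several ingredients come from earlier work. Realizing a presentation by surgery on a sum of copies of $S^1\times S^3$ is due to Kervaire \cite{Ke}, and equations of this kind are those of Levine's algebraic closure \cite{Le}. Cochran and Davis \cite{CD} tied cancelling knots at the two ends of an annulus in a slice disk exterior. That covers whose order is not a prime power give obstructions special to ribbon surfaces goes back to Casson and Gordon \cite{CG1,CG2}; see also \cite{Fr}. Our Betti number inequality is a version for finite covers of the counts of characters in \cite{Gi,GL}. Quotients of link groups that are invariant under twisting are due to D\k{a}bkowski and Przytycki \cite{DP}.

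\subsection{Organization}
Section 2 collects facts about branched covers, twisting, infection and signatures. Section 3 describes the finite group and the equation. In Section 4 we construct the link and its smooth surface. In Section 5 we choose the infecting knots. In Section 6 we prove Theorem \ref{main} and Corollary \ref{cor}.

\subsection{Further developments}
Theorem \ref{main} says nothing about the seven connected surfaces with $b_1\le2$. In particular it does not settle the problem of Fox, or its analogue for M\"obius bands. Our links are also very large, and we have not optimized the constant.

\begin{quest}
Does every knot that bounds a smooth M\"obius band bound a ribbon one? Is $\gamma_r$ bounded above by a function of $\gamma_4$?
\end{quest}

\section{Preliminaries}

Throughout, $\ell$ is a fixed prime greater than $18522$, and
\[(p_0,p_1,p_2,p_3)=(3,3,7,\ell),\qquad N=p_0p_1p_2p_3=63\ell.\]

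\subsection{Double branched covers}
Let $F$ be a surface for $L$. Write $M_L$ and $W_F$ for the double covers of $S^3$ and $B^4$ branched along all of $L$ and $F$. Since $F$ has a normal bundle \cite[Section 9.3]{FQ}, $W_F$ is an oriented manifold with boundary $M_L$, and $\chi(W_F)=1+h(F)$.

Let $\Gamma(L)$ and $\Gamma(F)$ be the quotients of $\pi_1(S^3\setminus L)$ and $\pi_1(B^4\setminus F)$ by the squares of all meridians. Each has a \textbf{\textit{parity}} homomorphism onto $\Z/2$ that is nontrivial on every meridian. We write $\Gamma^{\ev}$ for the kernel of a parity homomorphism. Then $\Gamma(L)^{\ev}=\pi_1(M_L)$ and $\Gamma(F)^{\ev}=\pi_1(W_F)$. If $F$ is homotopy-ribbon, the first of these groups maps onto the second.

\begin{lem}\label{betti}
Let $W$ be a compact connected oriented four-manifold with connected boundary $M$, and suppose that $\pi_1(M)\to\pi_1(W)$ is onto. For every field $\F$,
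\[2b_1(W;\F)\ge b_1(M;\F)+1-\chi(W).\]
For every unitary representation $\alpha$ of $\pi_1(W)$,
\[b_2(W;\alpha)\le\chi(W)\dim\alpha+b_1(M;\alpha).\]
\end{lem}

\begin{proof}
The preimage of $M$ in the universal cover of $W$ is connected. Hence $H_1(W,M)$ and $H^1(W,M)$ vanish with any local coefficients, and so does $H_3(W)$ by duality. Also $H_1(M)\to H_1(W)$ is onto. The second inequality now follows by computing the Euler characteristic. For the first, use $b_2(W)=\chi(W)-1+b_1(W)$, duality, and the exact sequence $H_2(W,M)\to H_1(M)\to H_1(W)$.
\end{proof}

\subsection{Finite quotients and twisting}
Let $\Gamma$ be a finitely generated group with a parity. Put $\Gamma^{(0)}=\Gamma^{\ev}$. For $0\le i\le3$, let $\Gamma^{(i+1)}$ be generated by the commutators and the $p_i$-th powers of elements of $\Gamma^{(i)}$. The quotient $\Gamma_i=\Gamma/\Gamma^{(i)}$ is finite and is functorial for parity-preserving homomorphisms. Every even element of $\Gamma_4$ has order dividing the odd number $N$.

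If $i\le3$ and $\Gamma^{(i)}\subset\mathcal K\subset\Gamma$, then $[\mathcal K,\mathcal K]\mathcal K^{p_i}$ contains $\Gamma^{(4)}$. Therefore
\begin{equation}\label{level}
H_1(\mathcal K;\F_{p_i})=H_1(\mathcal K/\Gamma^{(4)};\F_{p_i}).
\end{equation}

An \textbf{\textit{$N$-move}} inserts or deletes $N$ consecutive half twists in two parallel strands of a link.

\begin{lem}[Compare \cite{DP}]\label{move}
An $N$-move does not change $\Gamma(L)_4$. The isomorphism is compatible with loops that avoid the twist region.
\end{lem}

\begin{proof}
Let $p,q$ be the meridians entering the twist region. A half twist replaces $(p,q)$ by $(pqp,p)$; that is, it multiplies both on the left by $pq$. So the two Wirtinger presentations agree once the relation $(pq)^N=1$ is added. This relation holds in $\Gamma_4$ on both sides.
\end{proof}

\subsection{Infection}
Let $\{\eta_j\}$ be an unlink in a three-ball, disjoint from a tangle in that ball, and let $J_j$ be knots. \textbf{\textit{Infection}} replaces a neighborhood of $\eta_j$ by the exterior of $J_j$. The longitude of $J_j$ is glued to the meridian of $\eta_j$, and the meridian of $J_j$ to the longitude of $\eta_j$. The result is again a ball. The effect on the tangle is to tie $J_j$ into the strands that cross a spanning disk of $\eta_j$, so its endpoints and the way they are matched do not change. If $\eta_j$ is the linking circle of a band, infection ties a knot in the band.

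We call a knot $J$ \textbf{\textit{admissible}} if its Conway polynomial is congruent to $1$ modulo $N$.

\begin{lem}\label{invisible}
Let $L$ be obtained from a link $P$ by infection by admissible knots along even curves. Then $\Gamma(L)_4\cong\Gamma(P)_4$. The covers of $M_L$ and $M_P$ that correspond to the subgroups $\Gamma^{(4)}$ have the same first homology over $\F_3$.
\end{lem}

\begin{proof}
Collapsing each knot exterior to a solid torus gives a surjection $\Gamma(L)\to\Gamma(P)$. Its kernel is generated by conjugates of the images of the commutator subgroups $\pi'$ of the knot groups. The Alexander polynomial of an admissible knot is a unit modulo each prime $p$ dividing $N$, so $H_1(\pi';\F_p)=0$. By induction on $i$, each conjugate of $\pi'$ maps into $\Gamma(L)^{(i)}$ for $i\le4$. It then maps to zero in $H_1(\Gamma(L)^{(4)};\F_3)$.
\end{proof}

Let $\Omega$ be the set of $N$-th roots of unity with positive imaginary part, and let $\sigma_J$ be the Levine--Tristram signature function. The next lemma is a variant of the theorem of Cha and Livingston \cite{CL}.

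\begin{lem}\label{independent}
There is an integer $\kappa>0$ such that every function $\Omega\to\kappa\Z$ is the restriction of $\sigma_J$ for some admissible knot $J$.
\end{lem}

\begin{proof}
Parametrize the open upper half circle by $y=|1-\omega|^2\in(0,4)$. Every polynomial $1+Naz^2+Nbz^4$ with $a,b\in\Z$ is the Conway polynomial of a knot. The Alexander polynomial of this knot takes the value $1-Nay+Nby^2$ at $\omega$. Fix a rational $y_0\in(0,4)$ and take $a=y_0b$ with $b$ large. Then there are two simple roots, as close as we like to $0$ and to $y_0$.

The signature vanishes near $y=0$, jumps by $\pm2$ at each of these roots, and is otherwise locally constant. Taking $y_0$ near $4$, we get a nonzero constant function on $\Omega$. Other choices give a function on $\Omega$ with exactly one jump, between any two consecutive points we wish. These functions span $\Q^\Omega$. Finally, connected sums and mirror images of admissible knots are admissible.
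\end{proof}

\subsection{Signature defects}
Let $M$ be a closed oriented three-manifold with a map to $BG$, where $G$ is finite, and let $\alpha$ be a unitary representation of $G$. Some positive multiple $rM$ bounds a four-manifold $W$ over $BG$. Put
\[\rho(M,\alpha)=\tfrac1r\bigl(\operatorname{sign}_\alpha(W)-\dim\alpha\cdot\operatorname{sign}(W)\bigr).\]
This does not depend on $W$, even if topological manifolds are allowed, because twisted signatures are bordism invariants and $BG$ is rationally acyclic. For zero-surgery on $J$, and the character that sends the meridian to a root of unity $\omega$, we have $\rho=\epsilon\,\sigma_J(\omega)$. Here $\epsilon$ is a sign that depends only on conventions \cite[Lemma 3.1]{CG1}.

We need only a rough form of Litherland's satellite formula \cite{Li}.

\begin{lem}\label{satellite}
Let $M'$ be obtained from $M$ by replacing neighborhoods of disjoint curves $\eta_1,\dots,\eta_q$ by the exteriors of knots $J_1,\dots,J_q$, with longitudes glued to meridians. Pull $\alpha$ back to $M'$ by the collapse map. Then
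\[\Bigl|\rho(M',\alpha)-\rho(M,\alpha)-\epsilon\sum_j\sum_{\omega}\sigma_{J_j}(\omega)\Bigr|\le2q\dim\alpha,\]
where $\omega$ runs over the eigenvalues of $\alpha(\eta_j)$, with multiplicity.
\end{lem}

\begin{proof}
Glue $S^3_0(J_j)\times I$ to $M\times I$ by identifying the surgery solid torus in $S^3_0(J_j)\times\{1\}$ with the neighborhood of $\eta_j\times\{1\}$. We get a cobordism over $BG$ from $M\sqcup\bigsqcup_jS^3_0(J_j)$ to $M'$. By Mayer--Vietoris, its second homology modulo the image of the boundary has dimension at most $q\dim\alpha$ with coefficients in $\alpha$, and at most $q$ with trivial coefficients. This bounds both signatures. On $S^3_0(J_j)$ the representation is a sum of characters.
\end{proof}

\section{An equation over a finite group}\label{sec:group}

Let $V_2=\F_7^3$, with basis $\mathbf e_j$ indexed by $j\in\Z/3$. Define linear maps
\[X\mathbf e_j=\mathbf e_{j+1},\qquad Y\mathbf e_j=2^j\mathbf e_j,\qquad s\,\mathbf e_j=\mathbf e_{-j}.\]
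Then $YX=2XY$, so $X$ and $Y$ generate a Heisenberg group of order $27$. Its center is the group of scalars $\{1,2,4\}$. Conjugation by $s$ inverts $X$ and $Y$ and fixes the scalars. Put
\[V_0=\langle X\rangle\cong\F_3,\qquad V_1=\langle Y,2\rangle\cong\F_3^2,\qquad Q_0=\langle s\rangle,\qquad Q_{i+1}=V_i\rtimes Q_i.\]
The projection to $Q_0$ gives $Q_i$ a parity, and $Q_i^{(i)}=1$. The even subgroups of $Q_0,Q_1,Q_2$ have orders $1,3,27$. The group $Q=Q_3$ has order $18522$, which is twice an odd number.

The module $V_2$ is irreducible, since $Y$ has distinct eigenvalues and $X$ permutes its eigenlines. So $Q$ is generated by $s$ and the three odd involutions
\[\hat c_1=Xs,\qquad\hat c_2=Ys,\qquad\hat c_3=(\mathbf e_1-\mathbf e_2)s.\]
Let $\hat g\in Q$ be the scalar $4$, and let $\hat v=\hat g^{-1}\mathbf e_0$, the product being taken in $Q$. Both elements commute with $s$.

\begin{lem}\label{equation}
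If $z\in Q$ commutes with $s$, then $z^{-1}\hat gz^2\hat v\ne1$.
\end{lem}

\begin{proof}
The centralizer of $s$ in $Q_2$ is the abelian group generated by $s$ and the scalars. So $z^{-1}\hat gz^2\hat v$ has the same image in $Q_2$ as $z$, and we may assume that $z\in V_2$. In additive notation the element is then $-z+4\cdot2z+\mathbf e_0=\mathbf e_0$.
\end{proof}

Fix words $g$ and $v_0$ in the letters $s,c_1,c_2,c_3$ that evaluate to $\hat g$ and $\hat v$ when $c_j\mapsto\hat c_j$. With one more letter $d$, put
\[v=v_0\,d\,s.\]

\section{The link and its smooth surface}

Fix $S$ as in Theorem \ref{main}. Put $h=b_1(S)$ and $n=\max\{1,\lfloor h/4\rfloor\}$, so that $n\ge h/7$. We perform one construction $n$ times. Its copies carry a superscript $k\in\{1,\dots,n\}$, which we omit when $k$ is fixed.

\subsection{A description of the four-ball}
Let $U_0\subset S^3$ be an unlink with $4n+1$ components. Its group is free on meridians that we name $s$ and $c_1^k,c_2^k,c_3^k,d^k$. Thus each $k$ has its own copies of the words $g,v_0,v$. Choose $2n$ disjoint balls $B^k_\pm$ away from $U_0$, each joined to the base point by a path.

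Attach a one-handle to $B^4$ along each pair $B^k_-\cup B^k_+$, and call the result $Z_0$. The $k$-th handle contributes a \textbf{\textit{neck}} $S^2\times[-1,1]$ to $\partial Z_0$.

Choose disjoint oriented knots $w^k$ in $\partial Z_0\setminus U_0$ as follows. The knot $w^k$ passes three times along the $k$-th neck and misses the others. Passes $1$ and $2$ go from $B_-$ to $B_+$, and pass $3$ goes from $B_+$ to $B_-$. Let $\lambda_i\subset S^3$ be the arc of $w^k$ that follows pass $i$. We require that $\lambda_1,\lambda_2,\lambda_3$, closed up through the balls and their base paths, represent
\[1,\qquad g^{-1},\qquad v^{-1}\]
in $\pi_1(S^3\setminus U_0)$. Take four parallel copies of $w^k$, numbered in order across a thin annulus. They meet the neck in twelve segments $\{\mathrm{pt}\}\times[-1,1]$. Label the corresponding points of $S^2$ by pairs $(i,j)$, where $i$ is the pass and $j$ is the copy.

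Push each $w^k$ into a collar of $\partial Z_0$, and do surgery on it with the framing given by the annulus. Call the result $Z$. Then $\partial Z=\partial Z_0$.

\begin{lem}\label{ball}
The components of $U_0$ and the $4n$ parallel copies of the knots $w^k$ bound disjoint smooth disks in $Z$. Attaching a three-handle $B^3\times[-1,1]$ to $Z$ along each neck gives a manifold diffeomorphic to $B^4$.
\end{lem}

\begin{proof}
Run all the curves down the collar. The four copies of $w^k$ meet the boundary $S^1\times S^2$ of the surgery region in four circles $S^1\times\{\mathrm{pt}\}$, and these bound parallel disks in $D^2\times S^2$. The unlink $U_0$ misses the surgery regions and is capped off below them.

The union of $Z_0$ and the three-handles is $B^4\#n(S^1\times S^3)$. If $x_k$ is the generator of its fundamental group that comes from the $k$-th summand, then $w^k$ is homotopic to $x_kx_kx_k^{-1}=x_k$. Homotopic links in a four-manifold are isotopic. So we have done surgery on a standard circle in each summand, and with either framing this turns the summand into $S^4$.
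\end{proof}

The boundary of this four-ball is the original $S^3$, with $B^k_\pm$ identified with the ends $B^3\times\{\pm1\}$ of the $k$-th three-handle. These two identifications induce opposite orientations on $B^3$.

\subsection{Tangles}
Let $T^k\subset B^3$ be a six-string tangle whose endpoints are the twelve points $(i,j)$. Adding the six strips $T^k\times[-1,1]$ to the four disks bounded by the copies of $w^k$ gives a smooth surface $S^k\subset B^4$ with $\chi(S^k)=-2$. The surfaces $S^k$ are disjoint from one another and from the disks bounded by $U_0$. The homeomorphism type of $S^k$ depends only on how $T^k$ matches its endpoints.

Let $T_0$ be the trivial tangle that joins $(i,1)$ to $(i,2)$ and $(i,3)$ to $(i,4)$ for each $i$, by arcs pushed in from the thin annulus. Let $t_{a,i}$ and $t_{b,i}$ be the standard meridians of these two strings. We represent them by loops near $\partial B^3$. For a loop $t$ in $B^3$, write $t^\pm$ for its copies in $B_\pm$.

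\begin{lem}\label{unlink}
If every $T^k$ is $T_0$, then $U=U_0\cup\bigcup_k\partial S^k$ is an unlink. The group $\Gamma(U)$ is the free product of groups of order two generated by $s$ and, for each $k$, by
\[c_1,\ c_2,\ c_3,\ d,\ a_1,\ a_2,\ a_3,\ b_1,\ b_2,\ b_3.\]
For $f=a$ and $f=b$ we have
\begin{equation}\label{ends}
\begin{aligned}
t_{f,1}^-&=vf_3v^{-1},&\qquad t_{f,2}^-&=f_1,&\qquad t_{f,3}^-&=f_3,\\
t_{f,1}^+&=f_1,& t_{f,2}^+&=f_2,& t_{f,3}^+&=gf_2g^{-1}.
\end{aligned}
\end{equation}
\end{lem}

\begin{proof}
The link $\partial S^k$ bounds six thin disks in $S^3\setminus U_0$, two running along each arc $\lambda_i$. All these disks are disjoint. Shrinking each of them toward the initial point of its arc shows that $U$ is an unlink. It also shows that the meridians $a_i,b_i$ at these initial ends complete the meridians of $U_0$ to a basis. The meridian at the other end of a disk is $[\lambda_i]^{-1}f_i[\lambda_i]$. This gives \eqref{ends}.
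\end{proof}

\begin{lem}\label{types}
Every compact connected surface with nonempty boundary and $b_1=3$ occurs as $S^k$ for some tangle that is obtained from $T_0$ by $N$-moves in the interior of $B^3$.
\end{lem}

\begin{proof}
Since $N$ is odd, products of $N$-th powers of the braid generators induce every permutation of the twelve points. So every matching can be realized. There are five surfaces to produce.

Suppose first that each string joins two points of the same pass. Then each pass carries a matching of $\{1,2,3,4\}$. The boundary circles of $S^k$ that run along $\lambda_i$ are the cycles formed by the matchings at the two ends of $\lambda_i$. There are two such circles if these matchings agree, and one otherwise.

Use $(13)(24)$ in pass $1$ and $(12)(34)$ in passes $2$ and $3$. The surface is connected and has four boundary circles, so it is a sphere with four holes. Using three different matchings gives a connected surface with three boundary circles, a projective plane with three holes.

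In either example, take a string $pq$ of pass $1$ and a string $p'q'$ of pass $2$. Replace them by $pp',qq'$ or by $pq',qp'$. In $B_+$ this merges the circle along $\lambda_1$ with a circle along $\lambda_2$. In $B_-$ it merges the result with the circle along $\lambda_3$. From the second example we obtain the surface with one boundary circle. From the first we obtain a surface with two. In that case the four unchanged strips still connect the four disks, so exactly one of the two replacements gives an orientable surface.
\end{proof}

\subsection{Bands}
The surface $S$ is a boundary connected sum of annuli, M\"obius bands and punctured tori. We can collect some of the summands into $n$ blocks, each with first Betti number $3$ or $4$. A block with $b_1=4$ is obtained by attaching a band to a connected surface with $b_1=3$. By Lemma \ref{types}, we can therefore choose the tangles $T^k$ so that $S$ is obtained abstractly by attaching bands to
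\[S_0=S^1\sqcup\dots\sqcup S^n\sqcup(\text{the $4n+1$ disks bounded by }U_0).\]
Here $S^1,\dots,S^n$ are the surfaces $S^k$ constructed above. The number of bands is $\chi(S_0)-\chi(S)=2n+h$.

We realize each band in $S^3$ in a special way. By an isotopy outside the balls $B^k_\pm$, bring the two arcs to be joined side by side, with the required relative direction. By a further isotopy, insert $N$ half twists followed by $N$ opposite half twists. Now attach a flat band that runs on the left of the first twist region, from just below it to just above it. As $N$ is odd, the feet of the band lie on different arcs, as required.

If we delete the two twist regions by $N$-moves, the band move just splits a small unknot off the left arc. The linking circle of the band then represents the product of a meridian of this unknot and a meridian of that arc.

Attach all the bands in this way, in disjoint balls that miss the $B^k_\pm$. Call the resulting link $P$, and call the linking circles of the bands $\delta_1,\dots,\delta_{2n+h}$. Then $P$ is related by $N$-moves to the split union of $U$ and $2n+h$ unknots. Lemmas \ref{move} and \ref{unlink} give the following.

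\begin{lem}\label{pattern}
We have $\Gamma(P)_4\cong\Psi_4$, where $\Psi$ is a free product of $1+12n+h$ groups of order two with odd generators. The formulas \eqref{ends} hold in $\Gamma(P)_4$. The quotient of $\Gamma(P)_4$ by all the $\delta_j$ is generated by $s$ and the $10n$ elements listed in Lemma \ref{unlink}. \qed
\end{lem}

\subsection{The link}
Put $t_0=t_{a,3}$, and fix an order on the other five loops $t=t_{f,i}$. For $u=(u_t)\in\{0,\dots,\ell-1\}^5$ define
\[\eta_u=\prod_{t\ne t_0}(t\,t_0)^{u_t}.\]
Represent these words by disjoint curves near $\partial B^3$, away from the tangle and from the $N$-moves. After crossing changes among the curves, they form an unlink in $B^3$.

Infect $T^k$ along each $\eta_u$ by a knot $J^k_u$. Infect the $j$-th band along $\delta_j$ by a knot $J_j$. Let $L$ be the resulting link. It is obtained from $P$ by infection along the even curves $\delta_j$ and $\eta_u^{k,\pm}$. With a suitable orientation of $B^3$, the knot used along $\eta_u^{k,+}$ is $J_u^k$ and the knot used along $\eta_u^{k,-}$ is its mirror image.

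\begin{prop}\label{smooth}
For every choice of the infecting knots, $L$ bounds a smoothly and properly embedded copy of $S$ in $B^4$.
\end{prop}

\begin{proof}
Infection changes neither the matchings of the tangles $T^k$ nor the way the bands are attached. So the construction above still embeds $S_0$ in $B^4$, and we add the bands in a collar of $S^3$.
\end{proof}

\section{Relations forced by signatures}

\begin{prop}\label{forced}
There are admissible knots $J_j$ and $J_u^k$ with the following property. If $F$ is a homotopy-ribbon surface for $L$ with $h(F)\le2h$, then in $\Gamma(F)_4$:
\begin{enumerate}[\rm(a)]
\item every $\delta_j$ is trivial;
\item for all $k$ and $u$, the element $\eta_u^{k,+}$ is conjugate to $\eta_u^{k,-}$ or to its inverse.
\end{enumerate}
\end{prop}

\begin{proof}
In this proof a constant is a number that depends on $P$ and the infection curves, but not on the admissible knots or on $F$. By Lemma \ref{invisible}, $\Gamma(F)_4$ is a quotient of the fixed finite group $\Gamma(P)_4$. An irreducible unitary representation $\alpha$ of $\Gamma(F)_4$ is therefore one of finitely many representations of $\Gamma(P)_4$. In particular $\dim\alpha$ and $|\rho(M_P,\alpha)|$ are bounded by constants.

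The representation $\alpha$ is trivial on $\Gamma(L)^{(4)}$. So $b_1(M_L;\alpha)$ is at most $\dim\alpha$ times the rational first Betti number of the corresponding cover of $M_L$. That number is at most the first Betti number over $\F_3$, which is a constant by Lemma \ref{invisible}. The same applies to the trivial representation. By Lemma \ref{betti}, the twisted and untwisted second Betti numbers of $W_F$ are bounded by a constant. Since $\alpha$ extends over $W_F$, so is $|\rho(M_L,\alpha)|$.

For an even element $\gamma$ and $\omega\in\Omega$, let $m(\gamma,\omega)$ be the sum of the multiplicities of $\omega$ and $\bar\omega$ as eigenvalues of $\alpha(\gamma)$. Each infection curve has two lifts to $M_P$, and they are conjugate in $\Gamma(P)_4$. Lemma \ref{satellite} therefore shows that
\[
\sum_{\omega\in\Omega}\Bigl(\sum_j m(\delta_j,\omega)\,\sigma_{J_j}(\omega)+\sum_{k,u}\bigl(m(\eta_u^{k,+},\omega)-m(\eta_u^{k,-},\omega)\bigr)\,\sigma_{J_u^k}(\omega)\Bigr)
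\]
is bounded in absolute value by a constant. The coefficients of the signatures in this sum are integers bounded by a constant.

By Lemma \ref{independent}, we may take the numbers $\sigma_{J_j}(\omega)$ and $\sigma_{J_u^k}(\omega)$ to be $\kappa$ times distinct positive powers of an integer $R$. If $R$ is large enough in terms of these constants, every coefficient must vanish.

All eigenvalues of an even element are $N$-th roots of unity. Hence $\alpha(\delta_j)=1$, and $\alpha(\eta_u^{k,+})$ and $\alpha(\eta_u^{k,-})$ have traces with the same real part. This holds for every irreducible $\alpha$. The first statement gives (a). The second shows that $\chi(\eta)+\chi(\eta^{-1})$ takes the same value at $\eta_u^{k,+}$ and $\eta_u^{k,-}$ for every class function $\chi$, which gives (b).
\end{proof}

\section{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{main}]
Choose $L$ by Proposition \ref{forced}. By Proposition \ref{smooth} it bounds a smooth copy of $S$. Let $F$ be a homotopy-ribbon surface for $L$, and write $h(F)=h+e$. We may assume $e\le h$. We will show that $n\le35547\,e$. Since $n\ge h/7$, this gives $e>10^{-6}h$.

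\medskip
\emph{Step 1: Generators.}
Put $G=\Gamma(F)_4$. By Lemma \ref{pattern} and Proposition \ref{forced}(a), $G$ is generated by $s$ and ten odd involutions for each $k$. We call $c_1,c_2,c_3,a_2,a_3,b_3$ \textbf{\textit{primary}}, and $a_1,b_1,b_2,d$ \textbf{\textit{secondary}}. Fix $k$. We claim:

\begin{itemize}
\item[$(*)$] Suppose that in some quotient of $G$ we have $a_2=a_3=b_3=s$, and that $g$ and $v_0$ commute with $s$ there. Then in this quotient the secondary generators and all the $t^\pm_{f,i}$ equal $s$.
\end{itemize}

Indeed, \eqref{ends} gives $t_0^-=t_0^+=s$. Apply Proposition \ref{forced}(b) to the word $t\,t_0$. It shows that $t^-=s$ if and only if $t^+=s$, for each of the loops $t$. Taking $t=t_{b,3}$ gives $b_2=s$. Taking $t=t_{a,2}$ and $t=t_{b,2}$ gives $a_1=b_1=s$. Taking $t=t_{a,1}$ shows that $v=v_0ds$ commutes with $s$, so $(ds)^2=1$. As $ds$ has odd order, $d=s$. The claim now follows from \eqref{ends}.

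\medskip
\emph{Step 2: A lower bound.}
Let $0\le i\le3$, and let $\phi\colon G\to Q_i$ be a parity-preserving homomorphism with $\phi(s)=s$. Put
\[\mathcal K=\ker\phi,\qquad A=H_1(\mathcal K;\F_{p_i}),\qquad r=|\phi(G)|/2.\]
Conjugation makes $A$ a module over $\phi(G)$.

The homomorphism $\phi$ determines connected $r$-fold covers $\widetilde M$ and $\widetilde W$ of $M_L$ and $W_F$, and $\pi_1(\widetilde M)\to\pi_1(\widetilde W)$ is onto. Since $Q_i^{(i)}=1$, we may use \eqref{level}. It gives $H_1(\widetilde W;\F_{p_i})=A$. Together with Lemmas \ref{invisible} and \ref{pattern}, it also identifies $H_1(\widetilde M;\F_{p_i})$ with the first homology of a subgroup of index $r$ in $\Psi^{\ev}$. The group $\Psi^{\ev}$ is free of rank $12n+h$, so
\[b_1(\widetilde M;\F_{p_i})=1+r(12n+h-1).\]
Also $\chi(\widetilde W)=r(1+h+e)$. Lemma \ref{betti} gives
\begin{equation}\label{lower}
\dim A\ge1+r\Bigl(6n-1-\frac e2\Bigr).
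\end{equation}

\medskip
\emph{Step 3: An upper bound.}
We say that $\phi$ is \textbf{\textit{standard at $k$}} if it sends each $c_j^k$ to the image of $\hat c_j$ in $Q_i$, and sends $a_2^k,a_3^k,b_3^k$ to $s$. In that case $\phi(g)$ and $\phi(v_0)$ commute with $s$, so $(*)$ applies to $\phi(G)$. Let $\beta$ be the number of indices at which $\phi$ is not standard.

Let $\Phi$ be the free product of groups of order two on the following generators: $s$, the primary generators at standard indices, and all ten generators at the other indices. By $(*)$, $\Phi$ maps onto $\phi(G)$. The kernel $\mathcal L$ of this map is free of rank $1+r(6n+4\beta-1)$, and its image $A'$ in $A$ is a submodule.

Let $E=G/[\mathcal K,\mathcal K]\mathcal K^{p_i}$, an extension of $\phi(G)$ by $A$. The image of $\Phi$ in $E/A'$ projects isomorphically onto $\phi(G)$. So $(*)$ applies to $E/A'$ at every standard index, and the generators omitted from $\Phi$ equal $s$ there. Hence $\Phi$ maps onto $E/A'$, and $A'=A$.

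It follows that $\Phi\to E$ and $H_1(\mathcal L;\F_{p_i})\to A$ are onto. By \eqref{lower}, the kernel $D$ of the second map satisfies
\begin{equation}\label{kernel}
\dim D\le r\Bigl(4\beta+\frac e2\Bigr).
\end{equation}

\medskip
\emph{Step 4: A homomorphism to $Q$.}
We construct homomorphisms $\phi_i\colon G\to Q_i$ as in Step 2, each lifting the one before. Write $\beta_i$ for the number of indices at which $\phi_i$ is not standard. Let $\phi_0$ be the parity. Then $\beta_0=0$, and \eqref{kernel} shows that $e\ge0$.

Suppose $\phi_i$ is given, with $i\le2$, and use the notation of Step 3. Lifts of $\Phi\to Q_i$ to $V_i\rtimes Q_i$ that send $s$ to $s$ correspond to cocycles $\Phi\to V_i$ that vanish on $s$. The space of these cocycles is a direct sum $\mathcal Z=\bigoplus_k\mathcal Z_k$, where $\mathcal Z_k$ records the values on the generators with index $k$.

A cocycle restricts to a linear map $H_1(\mathcal L;\F_{p_i})\to V_i$. The corresponding lift factors through $E$ exactly when this map vanishes on $D$, and it then defines a homomorphism on $G$. Such cocycles form a subspace $\mathcal Z'$ of codimension at most $\dim V_i\cdot\dim D$.

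Choose a basis of $\mathcal Z$ adapted to the direct sum. Some of its vectors span a complement of $\mathcal Z'$. So there is a set $I$ of at most $\dim V_i\cdot\dim D$ indices such that $\mathcal Z'$ projects onto $\bigoplus_{k\notin I}\mathcal Z_k$. We can therefore choose a lift $\phi_{i+1}$ that is standard at every $k\notin I$ at which $\phi_i$ is standard. By \eqref{kernel},
\[\beta_{i+1}\le\beta_i+r\dim V_i\cdot\Bigl(4\beta_i+\frac e2\Bigr).\]
For $i=0,1,2$ the number $r\dim V_i$ is at most $1,6,81$ respectively. Hence
\begin{equation}\label{bad}
\beta_1\le\tfrac12e,\qquad\beta_2\le\tfrac{31}2e,\qquad\beta_3\le5078\,e.
\end{equation}

From now on $\phi=\phi_3$ and $\beta=\beta_3$. Thus $A=H_1(\mathcal K;\F_\ell)$. We write $[\gamma]\in A$ for the class of $\gamma\in\mathcal K$.

\medskip
\emph{Step 5: A common conjugator.}
Fix a standard index $k$. By $(*)$, $\phi$ sends every $t^\pm$ to $s$. So $\Lambda^\pm(u)=[\eta_u^\pm]$ defines two linear maps $\F_\ell^5\to A$. By Proposition \ref{forced}(b), for each $u$ there is $z\in\phi(G)$ with $\Lambda^+(u)=\pm z\Lambda^-(u)$.

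Conjugation by $t_0^-$ inverts each $t^-t_0^-$, so $s$ acts as $-1$ on the image of $\Lambda^-$. Replacing $z$ by $zs$ if necessary, we can take the sign to be $+$. Thus $\F_\ell^5$ is the union of the subspaces $\ker(\Lambda^+-z\Lambda^-)$, of which there are at most $|Q|<\ell$. A vector space over $\F_\ell$ is not a union of fewer than $\ell$ proper subspaces. So there is one element $z\in\phi(G)$, depending only on $k$, such that
\begin{equation}\label{conj}
[t^+t_0^+]=z\,[t^-t_0^-]\qquad\text{for all the loops }t.
\end{equation}

\medskip
\emph{Step 6: The last count.}
Define $\Phi$ as in Step 3, but now omit $b_3$ as well at each standard index. It still maps onto $\phi(G)$. The kernel $\mathcal L$ is free of rank $1+r(5n+5\beta-1)$, and its image $A'$ is a submodule of $A$.

For an element $y\in G$ with $\phi(y)=s$, write $\bar y$ for the class of $ys$ in $A/A'$. If $y$ is an involution, then $s\bar y=-\bar y$. The subgroup $\mathcal K$ is normally generated by the image of $\mathcal L$ and the elements $ys$, where $y$ is a generator omitted from $\Phi$. Hence the classes $\bar y$ of the omitted generators generate the module $A/A'$.

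Fix a standard index $k$. If $\gamma\in\Phi$ and $\phi(\gamma)$ commutes with $s$, then $\gamma s\gamma^{-1}s\in\mathcal L$. The identity
\[\gamma y\gamma^{-1}s=\gamma(ys)\gamma^{-1}\cdot\gamma s\gamma^{-1}s\]
then shows that $\overline{\gamma y\gamma^{-1}}=\phi(\gamma)\bar y$. Also $(ds\,y\,sd)\,s=ds\cdot ys\cdot ds$. Therefore
\[\overline{gyg^{-1}}=\hat g\,\bar y,\qquad\overline{vyv^{-1}}=\hat v\,(2\bar d+\bar y).\]
Since $a_2$ and $a_3$ are among the generators of $\Phi$, we have $\bar a_2=\bar a_3=0$. So $\overline{t_0^\pm}=0$, and \eqref{conj} becomes $\overline{t^+}=z\,\overline{t^-}$. By \eqref{ends}, for $f=a$ and $f=b$,
\[\bar f_1=z\hat v\,(2\bar d+\bar f_3),\qquad\bar f_2=z\bar f_1,\qquad\hat g\bar f_2=z\bar f_3.\]
The case $f=a$ gives $\bar a_1=0$ and then $\bar d=0$. The case $f=b$ now shows that $\bar b_1,\bar b_2,\bar b_3$ each generate the same submodule $A_k\subset A/A'$, and that
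\begin{equation}\label{closing}
(z^{-1}\hat gz^2\hat v)\,\bar b_3=\bar b_3.
\end{equation}
The submodules $A_k$, for standard $k$, span $A/A'$.

We claim that $\dim A_k\le r/3$. A subgroup of $Q$ that properly contains $\langle s\rangle$ has order at least $6$, and $|\phi(G)|=2r$. So it is enough to show that $A_k=0$, or that such a subgroup of $\phi(G)$ preserves the line through a generator of $A_k$.

If $z$ does not commute with $s$, then $s$ and $z^{-1}sz$ are distinct. Both negate $\bar b_1$, because $z\bar b_1=\bar b_2$.

If $z$ commutes with $s$, then $y=z^{-1}\hat gz^2\hat v$ is nontrivial by Lemma \ref{equation}. It fixes $\bar b_3$ by \eqref{closing}, while $s$ negates $\bar b_3$. If $y=s$, then $\bar b_3=0$. Otherwise $\langle s,y\rangle$ is the required subgroup. This proves the claim.

Adding dimensions, we obtain
\[\dim A\le1+r(5n+5\beta-1)+\frac r3(n-\beta).\]
Comparison with \eqref{lower} gives $n\le7\beta+\frac34e$. By \eqref{bad}, $n\le35547\,e$, as required.
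\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
For (1) and (2), take $S$ to have one boundary circle. For (3), take $S$ to be a sphere with $k$ holes, and note that a connected orientable surface of genus $g$ with $k$ boundary circles has $b_1=2g+k-1$.

For (4), read a smooth surface $F$ as a movie from $S^3$ inward. A local maximum is then the birth of a small split unknot. Replace each birth by a band move that splits such an unknot off the link already present. If $F$ has $m$ local maxima, we obtain a ribbon surface $F'$ with $h(F')=h(F)+2m$. Theorem \ref{main} gives the bound on $m$.

Finally, take a smooth copy of $S$ bounded by $L$. Reorder its movie so that the births come first, followed by one band move joining each new circle to the rest of the link. This part of the movie is a concordance, and what remains is a ribbon copy of $S$.
\end{proof}

\end{document}
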